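# Freiman's theorem for products of codes, with optimal bounds in abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a system of quadrics in $k$ variables that has codimension at most $Kk$ in the space of all quadrics. We prove that, away from a small linear subspace, its solution set has degree linear in $k$. For the generically reduced components the bound is $2^{O(K)}k$. This gives a Freiman theorem for Schur products of codes, for every doubling constant. It gives the Eisenbud–Harris conjecture on hyperplane sections of curves, up to a constant factor in the number of points. It also gives the optimal form of the Freiman–Green–Ruzsa theorem: if $|A+A|\le K|A|$, then $A$ lies in a coset progression of rank $O(K)$ and size $2^{O(K)}|A|$.

## 1. Results

Mirandola and Zémor [MZ] proved analogues of the theorems of Kneser and Vosper for coordinatewise products of linear codes. In particular, an MDS code $\mathcal C$ of dimension $k$ and length at least $2k+1$ with $\dim\mathcal C^2=2k-1$ is a Reed–Solomon code. The natural goal of their programme is an analogue of Freiman's theorem: does $\dim\mathcal C^2\le Kk$ force a long code to come from an algebraic variety of small degree? We answer this through a statement about quadrics, which also sharpens Freiman's theorem itself.

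Throughout, $\mathbb F$ is an algebraically closed field of any characteristic, $K\ge1$ and $0<\varepsilon\le1$. Constants in $O(\cdot)$ are absolute unless a subscript is shown. The *rank* of a linear subspace of $\mathbb P^{k-1}$ is its dimension plus one. The *degree* of a closed set $V$ is the sum of the degrees of all its irreducible components, and $h_V$ is its Hilbert function.

**Theorem A.** *Let $X\subset\mathbb P^{k-1}$ be the scheme defined by a space of quadrics of codimension at most $Kk$.*

1. *There is a linear subspace $L$ of rank at most $\varepsilon k$ such that the irreducible components of $X$ not contained in $L$ have dimension $O(K/\varepsilon)$, and those among them along which $X$ is generically reduced have total degree at most $2^{O(K/\varepsilon)}k$.*
2. *One can choose $L$ so that, in addition, all the components not contained in $L$ have total degree at most $C(K,\varepsilon)\,k$.*

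Bézout's theorem gives only $2^{k-1}$. The subspace $L$ is needed, because $X$ may contain a complete intersection of about $\sqrt k$ quadrics in a subspace of rank about $\sqrt k$.

### Abelian groups

A *coset progression* of rank $r$ is a set
$$x_0+H+\{n_1x_1+\dots+n_rx_r:0\le n_i<N_i\},$$
where $H$ is a finite subgroup. Its *size* is $|H|N_1\cdots N_r$.

Let $A$ be a finite subset of an abelian group $G$, translated so that $0\in A$. Its *universal group* $G_A$ has generators $[a]$ for $a\in A$, with relations $[0]=0$ and $[a]+[b]=[a']+[b']$ whenever $a+b=a'+b'$. Write $G_A=\mathbb Z^d\oplus H$ with $H$ finite. Let $Q\subset\mathbb R^d$ be the convex hull of the image of $A$, with $\operatorname{vol}Q=1$ if $d=0$.

**Theorem B.** *Suppose that $|A+A|\le K|A|$.*

1. *We have $d=O(K)$ and $|H|\,d!\operatorname{vol}Q\le2^{O(K)}|A|$.*
2. *The set $A$ lies in a coset progression of rank $O(K)$ and size at most $2^{O(K)}|A|$.*
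3. *There is an absolute constant $C$ such that, if $G=\mathbb Z/p\mathbb Z$ with $p$ prime and $|A|\le2^{-CK}p$, then $A$ is Freiman isomorphic to a set of integers.*

All three statements are optimal up to the implied constants. This is shown, respectively, by $\{0,1,2,4,\dots,2^n\}$, by $\{0,e_1,\dots,e_n\}\subset\mathbb Z^n$, and by the non-rectifiable sets of size $O(\log p)$ in [BLR].

The qualitative form of (2) is due to Freiman [Fr] and Green–Ruzsa [GR1]. For the rank, and for the logarithm of the ratio of the size to $|A|$, Chang [Ch] obtained $K^{2+o(1)}$ in $\mathbb Z$, Schoen [Sc] obtained $K^{1+o(1)}$, and Sanders [Sa] obtained $K\log^{O(1)}(2K)$. Raghavan [Rg] has since improved the underlying covering theorem. To my knowledge, a bound linear in $K$ was known only in groups of bounded exponent, with a constant depending on the exponent [EL, JKR]. Earlier forms of (3) are in [BLR, GR2].

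### Codes, function fields and curves

The columns of a generator matrix of a code $\mathcal C$ give a set $\Gamma\subset\mathbb P^{k-1}$ with $h_\Gamma(2)=\dim\mathcal C^2$. The code may be defined over any field. Varieties are taken over its algebraic closure.

**Theorem C.**

1. *Let $\mathcal C$ be a code of dimension $k$ with $\dim\mathcal C^2\le Kk$ and dual distance greater than $\max(2,\varepsilon k+1)$. Then all but $O_{K,\varepsilon}(k)$ of its columns lie on a closed set $W$ of degree $O_{K,\varepsilon}(k)$ whose components have dimensions between $1$ and $O(K/\varepsilon)$. Every quadric through the columns contains $W$.*
2. *Let $S$ be a $k$-dimensional subspace of a field extension of $\mathbb F$ with $\dim S^2\le Kk$. Then a basis of $S$ is a point of an irreducible $\mathbb F$-variety $W\subset\mathbb P^{k-1}$ of dimension $O(K)$ and degree $O_K(k)$, whose quadratic equations are exactly the quadratic relations of that basis.*

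Conversely, an irreducible variety satisfies $h_W(2)\le\binom{\dim W+2}{2}\deg W$ [Cd]. So, up to constants and $O(k)$ coordinates, the codes of large dual distance with small square are exactly the evaluation codes on varieties of bounded dimension and degree $O(k)$. For subspaces of fields, the known structure theorem, conjectured in [BCZ] and proved by Couvreur and Zémor [CZ], covers $\dim S^2\le3k-4$.

**Theorem D.** *There is an absolute constant $C_0$ with the following property. Let $\Gamma\subset\mathbb P^{k-1}$ consist of $n>C_0k$ points in linearly general position, that is, the columns of an MDS code. Suppose that $h_\Gamma(2)=2k-1+\gamma$ with $0\le\gamma\le k-3$. Then all but at most $C_0k$ of the points lie on one irreducible curve of degree at most $k-1+\gamma$ and geometric genus at most $\gamma$.*

*If the characteristic is zero and $\Gamma$ is a general hyperplane section of an irreducible curve, then all of $\Gamma$ lies on this curve.*

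Eisenbud and Harris [EH] conjectured that points in uniform position lie on a curve of this degree once $n\ge2k+2\gamma+1$ and $\gamma\le k-4$. The known cases are $\gamma=0$ (Castelnuovo), $\gamma=1$ (Fano and [EH]; see [LY] for MDS codes), and $\gamma=2,3$ for points in symmetric position [Pe]. An infinitesimal version is in [Rt]. For general $\gamma$, the only bound I know is the exponential one given by Bézout's theorem.

**What is not proved.** The constants $C(K,\varepsilon)$ and $C_0$ are effective but of tower type. Theorem D gives neither the exact Eisenbud–Harris threshold nor, for arbitrary points in uniform position, the absence of exceptional points. The progression in Theorem B need not be proper, and Theorem B does not settle the polynomial Freiman–Ruzsa conjecture.

## 2. A covering lemma

For subspaces $U,B$ of a commutative algebra, $UB$ denotes the span of all products. The first lemma is standard and goes back to Flanders [Fl].

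**Lemma 1.** *Let $\beta:U\times B\to W$ be a bilinear map of finite-dimensional spaces. Choose $u_0$ so that $\beta(u_0,\cdot)$ has maximal rank, and let $B_0$ be its kernel. Then $\beta(U,B_0)\subset\beta(u_0,B)$.*

*Proof.* Choose $b_1,\dots,b_r$ such that the $\beta(u_0,b_i)$ form a basis of $\beta(u_0,B)$. Suppose that $b\in B_0$ and $\beta(u,b)\notin\beta(u_0,B)$. For general $t\in\mathbb F$, the vectors $\beta(u_0+tu,b_i)$ and $\beta(u_0+tu,b)=t\beta(u,b)$ are independent. This contradicts maximality. ∎

The next lemma plays the role of Ruzsa's covering lemma.

**Lemma 2.** *Let $U,B$ be finite-dimensional subspaces of a commutative $\mathbb F$-algebra, and let $m\ge1$ be an integer. There are $Y\subset U$ of dimension at most $m$ and $B_0\subset B$ of codimension at most $\dim(UB)/m$ such that $UB_0\subset YB$.*

*Proof.* Choose $y_1,\dots,y_m\in U$ in turn so that multiplication by $y_i$, viewed as a map
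$$B\longrightarrow UB/(y_1B+\dots+y_{i-1}B),$$
has maximal rank. These ranks sum to at most $\dim UB$, so for some $i$ the rank is at most $\dim(UB)/m$. Let $B_0$ be the corresponding kernel. Lemma 1 gives $UB_0\subset y_1B+\dots+y_iB$. ∎

## 3. Proof of Theorem A(1)

Let $R$ be the quotient of $\mathbb F[z_1,\dots,z_k]$ by the given quadrics, and put $S=R_1$. Thus $X=\operatorname{Proj}R$ and $\dim R_2\le Kk$. Fix $0<\delta\le1$ and put $m=\lceil K/\delta\rceil$.

We show that $R$ grows slowly, and that reduced points can be separated from one another by forms of degree $O(m)$. Both statements hold away from a small linear subspace.

**Lemma 3.** *There are $S_2\subset S$ of codimension at most $2\delta k$ and $Y_1,Y_2\subset S$ of dimension at most $m$ such that, for every $f\in S_2$ and $t\ge0$,*
$$fS\cdot S\subset Y_1Y_2S,\qquad \dim f^tR_{t+1}\le4^{t+m}k.$$

*Proof.* Lemma 2 with $U=B=S$ gives $S_1\subset S$ of codimension at most $\delta k$ with $SS_1\subset Y_1S$. Lemma 2 with $U=S$ and $B=S_1$ gives $S_2\subset S_1$, of codimension at most $\delta k$ in $S_1$, with $SS_2\subset Y_2S_1$. For $f\in S_2$ we get
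$$fS\cdot S\subset Y_2S_1S\subset Y_1Y_2S.$$
By induction, $f^tR_{t+1}\subset Y_1^tY_2^tS$. This space has dimension at most $\binom{t+m-1}{t}^2k$. ∎

For $p\in X$, let $S_p$ be the space of linear forms vanishing at $p$. Put $e=4m+1$. Call $p$ *good* if there are $g\in R_2$ with $g(p)\ne0$ and $Y\subset S_p$ with $\dim Y\le e$ such that
$$gS_p\subset YR_2. \tag{1}$$

**Lemma 4.** *The points of $X$ that are not good span a subspace of rank less than $\delta k$.*

*Proof.* Let $p_1,\dots,p_r\in X$ be linearly independent, with $r\ge\delta k$. We show that one of them is good. Note that $\dim R_2\le mr$.

For $J\subset\{1,\dots,r\}$ put $S_J=\bigcap_{i\in J}S_{p_i}$, which has codimension $|J|$ in $S$. Choose $J$ to maximize
$$\dim(S_JS)+2m|J|.$$
The maximum is at least $2mr$, so $|J|\ge r/2$. Maximality also gives
$$\dim(S_{J\setminus\{i\}}S)-\dim(S_JS)\le2m\qquad(i\in J). \tag{2}$$

By Lemma 2, there are $Y'\subset S_J$ of dimension at most $2m+1$ and $B_0\subset S$ of codimension at most $mr/(2m+1)$ with $S_JB_0\subset Y'S$. This codimension is less than $|J|$, so $B_0\not\subset S_J$. Choose $f\in B_0$ and $i\in J$ with $f(p_i)\ne0$, and put $p=p_i$.

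Choose $s\in S_{J\setminus\{i\}}$ with $s(p)\ne0$. By (2), there is $Y''\subset S_p$ of dimension at most $2m$ with $sS_p\subset S_JS+sY''$. Multiplying by $f$ gives
$$fs\,S_p\subset(Y'+Y'')R_2.$$
So $p$ is good, with $g=fs$. ∎

**Lemma 5.** *Let $\Lambda$ be a linear subspace, and let $p$ be a good point that is a reduced isolated point of the scheme $X\cap\Lambda$. Then some form of degree $T=3e+2$ is nonzero at $p$ and vanishes at every other point of $X\cap\Lambda$.*

*Proof.* Work in the quotient of $R$ by the equations of $\Lambda$. This ring is again defined by quadrics, and (1) still holds in it.

Choose a linear form $s$ with $s(p)\ne0$. Each defining quadric has the form $s\ell+q$ with $\ell\in S_p$ and $q\in\operatorname{Sym}^2S_p$. Since the tangent space at $p$ is zero, the forms $\ell$ span $S_p$. Hence $sS_p\subset S_p^2$ in the quotient ring.

Let $y_1,\dots,y_e$ span $Y$. By (1), $gsy_i\in gS_p^2\subset YR_2S_p$. So
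$$gs\,y_i=\sum_ja_{ij}y_j,$$
where the $a_{ij}$ are cubic forms vanishing at $p$. The determinant $\Delta=\det(gsI-(a_{ij}))$ has degree $3e$ and is nonzero at $p$. By Cramer's rule, $\Delta Y=0$. Then (1) gives $\Delta g\,S_p=0$.

At every point other than $p$, some element of $S_p$ is nonzero. Therefore $\Delta g$ is the required form. ∎

*Proof of Theorem A(1).* Take $\delta=\varepsilon/3$. Let $L$ be the span of the zero locus of $S_2$ and of the points that are not good. Its rank is at most $\varepsilon k$.

At a good point, (1) shows that the maximal ideal of the local ring of $X$ is generated by $e$ elements. So every component not contained in $L$ has dimension at most $e$.

Fix $d\le e$. Let $W$ be the union of the $d$-dimensional generically reduced components not contained in $L$. Choose $f\in S_2$ that vanishes identically on none of them. A general linear subspace $\Lambda$ of codimension $d$ meets $W$ transversally in $\deg W$ points. These are smooth points of $X$, they lie outside $L$, and $f$ is nonzero at each of them.

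Multiply the forms given by Lemma 5 for these points by $f^{T-1}$. Evaluation at the points shows that the products are linearly independent elements of $f^{T-1}R_T$. Lemma 3 gives
$$\deg W\le4^{T-1+m}k=4^{13m+4}k.$$
Now sum over $0\le d\le e$. ∎

## 4. Proof of Theorem B

The rule $[a]\mapsto a$ defines a homomorphism $\pi:G_A\to G$. Thus $a\mapsto[a]$ is a Freiman isomorphism onto its image, and we identify $A$ with that image. Put $k=|A|$ and $\nu=d!\operatorname{vol}Q$.

**Part (1).** Over $\mathbb C$, take variables $z_a$ for $a\in A$. Let $X$ be defined by the quadrics $z_az_b-z_{a'}z_{b'}$ with $a+b=a'+b'$. They span a space of codimension $|A+A|\le Kk$.

The open subscheme of $X$ on which all coordinates are nonzero is $\operatorname{Spec}\mathbb C[G_A]$. It is smooth and consists of $|H|$ tori of dimension $d$. Their closures $W_\chi$, for $\chi\in\widehat H$, are generically reduced components of $X$. We use three facts about them.

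- The group $\widehat H$ permutes them transitively by diagonal linear maps.
- Each has degree $\nu$, by Kushnirenko's theorem [Ku], since the image of $A$ generates $\mathbb Z^d$.
- Together they span $\mathbb P^{k-1}$, since the elements of $A$ are linearly independent in $\mathbb C[G_A]$.

Apply Theorem A(1) with $\varepsilon=1/2$. Let $\theta$ be the proportion of the $W_\chi$ contained in $L$, and choose $k$ independent points of $\bigcup_\chi W_\chi$. For a uniformly random $\tau\in\widehat H$, each of these points lies in $\tau L$ with probability at least $\theta$. Hence $\theta k\le\operatorname{rank}L\le k/2$.

At least half of the $W_\chi$ are therefore not contained in $L$. This gives $d=O(K)$ and $|H|\nu\le2^{O(K)}k$.

**Part (2).** Let $\Omega=Q-Q$. It is a symmetric lattice polytope containing $Q$. The Rogers–Shephard inequality [RS] gives $d!\operatorname{vol}\Omega\le4^d\nu$. By Stanley's theorem [St],
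$$|t\Omega\cap\mathbb Z^d|=\sum_{i=0}^dh_i^*\binom{t+d-i}{d}$$
for integers $t\ge0$, where the $h_i^*$ are nonnegative and sum to $d!\operatorname{vol}\Omega$. Using $\binom Nd\le2^d(3/2)^N$ and part (1), we obtain
$$|H|\,|t\Omega\cap\mathbb Z^d|\le\binom{t+d}{d}4^d|H|\nu\le(3/2)^t\,2^{O(K)}k. \tag{3}$$

Let $\lambda_1\le\dots\le\lambda_d\le1$ be the successive minima of $\Omega$. Choose independent lattice vectors $b_i\in\lambda_i\Omega$, and put
$$P=\Big\{\sum_in_ib_i:\ n_i\in\mathbb Z,\ 0\le n_i\le1/\lambda_i\Big\}\oplus H\ \subset\ (d\Omega\cap\mathbb Z^d)\oplus H.$$
Henk's inequality [He] gives $|\Omega\cap\mathbb Z^d|\le2^d\prod_i\lfloor2/\lambda_i+1\rfloor$. Since $\lfloor2x+1\rfloor\le2(\lfloor x\rfloor+1)$, it follows that
$$k\le|H|\,|\Omega\cap\mathbb Z^d|\le4^d|P|. \tag{4}$$

We finish with Chang's covering argument [Ch]. Choose a maximal set $\{a_1,\dots,a_n\}\subset A$ such that the $2^n$ sets $P+\sum_{i\in I}a_i$ are pairwise disjoint. These sets lie in $((n+d)\Omega\cap\mathbb Z^d)\oplus H$, so (3) gives
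$$(4/3)^n|P|\le2^{O(K)}k.$$
Thus $|P|\le2^{O(K)}k$, and $n=O(K)$ by (4). By maximality,
$$A\subset\Big\{\sum_i\epsilon_ia_i:\ \epsilon_i\in\{-1,0,1\}\Big\}+P-P.$$
The right side is a coset progression of rank $n+d$ and size at most $3^n2^d|P|$. Its image under $\pi$ is the required progression.

**Part (3).** For $C$ large, part (1) gives $|H|<p$, so $\pi(H)=0$. Then $\pi$ factors through $\mathbb Z^d$, and $A$ is Freiman isomorphic to its image in $\mathbb Z^d$. Every finite subset of $\mathbb Z^d$ is Freiman isomorphic to a set of integers. ∎

## 5. Proof of Theorem A(2)

Lemma 5 needs reduced points. For a code we have no control over the scheme structure, so a second argument is required.

In this section $V\subset\mathbb P^{k-1}$ is a closed set and $R$ is its **reduced** homogeneous coordinate ring. A form is *regular* if it vanishes identically on no component of $V$. Regular forms are not zero divisors, so $h_V$ is nondecreasing.

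For positive integers $m$ and $c$, an *$(m,c)$-model* of $V$ consists of integers $1\le a,b\le c$ and

- forms $x_1,\dots,x_m\in R_a$, whose span we call $Y$,
- a regular form $g\in R_{a-1}$,
- a subspace $B\subset R_b$ of dimension $D\le ck$ that contains a regular form,

such that
$$gR_1B\subset YB. \tag{5}$$
A model restricts to a model of any union of components of $V$.

Put $N_t=Y^tB$ and $N=\bigoplus_{t\ge0}N_t$. This is a graded module over a polynomial ring $P$ in $m$ variables, which act as $x_1,\dots,x_m$ and which we denote by the same letters. It has a presentation $N=P^D/\mathrm{Rel}$ with generators in degree zero. By (5), $gR_1N_t\subset N_{t+1}$.

**Proposition 6.** *If $V$ has an $(m,c)$-model, then $V\subset L\cup Z$, where $L$ is linear of rank at most $\varepsilon k$, $\dim Z\le m-1$ and $\deg Z=O_{m,c,\varepsilon}(k)$.*

The proof is an induction on $m$. Lemma 7 removes a set of controlled degree and leaves a set of slower growth. Lemma 8 uses the slower growth to remove one variable.

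**Lemma 7.** *Let $V$ have an $(m,c)$-model with $m\ge2$, and let $\theta>0$. Then $V\subset Z\cup V'$, where $\dim Z\le m-1$, $\deg Z=O_{m,c,\theta}(k)$, and $V'$ is a union of components of $V$ satisfying*
$$h_{V'}(T)\le\theta kT^{m-1}$$
*for some $T$ with $2c\le T=O_{m,c,\theta}(1)$.*

*Proof.* Put $\ell=5m+1$. Let $0<\eta<1$ be small in terms of $m,c,\theta$.

*Step 1: a scale at which $N$ is almost free.* Fix a monomial order on $P^D$. The initial submodule of $\mathrm{Rel}$ is a direct sum of monomial ideals $I_1,\dots,I_D$, and the monomials outside it form a basis of $N$. Let $d_j$ be the least degree of a monomial in $I_j$, with $d_j=\infty$ if $I_j=0$.

For $T=2c\lceil\ell/\eta\rceil^i$ with $0\le i<\lceil1/\eta\rceil$, the intervals $(\eta T,\ell T]$ are disjoint. Fix a value of $T$ whose interval contains $d_j$ for at most $\eta D$ indices $j$.

Let $N^0$ be the free summand of $P^D$ indexed by the $j$ with $d_j>\ell T$. The map $N^0\to N$ is injective in degrees at most $\ell T$. Let $N^1$ be its cokernel.

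We have $\dim P_t\le(t+1)^{m-1}$. Also $\dim(P/I_j)_t\le d_j(t+1)^{m-2}$, because a monomial not divisible by a given monomial has a smaller exponent in some variable. Treating the indices with $d_j\le\eta T$ and with $\eta T<d_j\le\ell T$ separately, we obtain
$$\dim N^1_t=O_m(\eta DT^{m-1})\qquad(t\le\ell T). \tag{6}$$

Let $P'=\mathbb F[x_1^T,\dots,x_m^T]\subset P$, with each $x_i^T$ now given degree one. The module $\bigoplus_jP_{jT}$ is free over $P'$. A basis consists of the $T^{m-1}$ monomials with all exponents less than $T$ and total degree divisible by $T$. In the new grading these have degree at most $m-1$.

Put $M=\bigoplus_jN_{jT}$, and take its minimal graded free resolution over $P'$:
$$0\to E_m\to\dots\to E_1\xrightarrow{\ \partial\ }E_0\to M\to0.$$
Then $E_0$ has rank at most $DT^{m-1}$ and is generated in degrees at most $m-1$.

The number of generators of $E_i$ of degree $j$ is the dimension of the degree $j$ part of the $i$th Koszul homology of $M$. This part involves only the terms of $M$ of degree at most $j$. The module $\bigoplus_jN^0_{jT}$ is free. So for $i\ge1$ and $j\le\ell$, the long exact sequence embeds this part in the Koszul homology of $\bigoplus_jN^1_{jT}$. By (6),
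$$E_1,\dots,E_m\text{ have }O_m(\eta DT^{m-1})\text{ generators of degree at most }\ell. \tag{7}$$

*Step 2: annihilating the failure of freeness.* Let $E^{\le t}$ be the subcomplex generated by the elements of degree at most $t$. Define
$$\mathcal H=\bigoplus_{i=1}^m\ \bigoplus_{t=0}^{\ell}\ \bigoplus_{j\le\ell-t}H^i\big(\operatorname{Hom}_{P'}(E^{\le t},P')\big)_j.$$
Only terms with $j\ge-t$ contribute, and the homomorphisms involved send generators to polynomials of degree at most $\ell$. By (7), $\dim\mathcal H=O_m(\eta DT^{m-1})$. We fix $\eta$ small enough that this is at most $\theta kT^{m-1}$.

For $v\in R_T$, multiplication by $g^Tv$ is an endomorphism of $M$ of degree one. It lifts to a chain map $\tilde v:E\to E$ of degree one, unique up to homotopy. Maps and homotopies of degree $r$ send $E^{\le t-r}$ into $E^{\le t}$. Hence precomposition with $\tilde v$ defines an operator on $\mathcal H$, sending the summand $(i,t,j)$ to the summand $(i,t-1,j+1)$. These operators depend linearly on $v$ and commute with each other.

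Apply Lemma 1 to the action $\mathcal H\times R_T\to\mathcal H$. We obtain $\xi\in\mathcal H$ and $U\subset R_T$ of codimension at most $\dim\mathcal H$ such that $U\xi=0$ and $U\mathcal H\subset R_T\xi$. By commutativity,
$$U(U\mathcal H)=0. \tag{8}$$

Let $V'$ be the union of the components of $V$ on which all of $U$ vanishes. Then $h_{V'}(T)\le\theta kT^{m-1}$. Choose $f\in U$ that vanishes identically on none of the other components. It remains to place these other components inside a suitable $Z$.

*Step 3: a lift that kills the relations of low degree.* Let $\mu$ be multiplication by $g^Tf$ on $M$. We claim that for $0\le r\le m$ there is a chain map
$$\varphi:E^{\le\ell-2r}\to E$$
of degree $2r$ that lifts $\mu^{2r}$ and has $\varphi_i=0$ for $i>m-r$.

For $r=0$, take the inclusion. Suppose that $\varphi$ is given for some $r<m$, and put $i=m-r$ and $t=\ell-2r$. Then $\varphi_i\partial=\partial\varphi_{i+1}=0$. So the coordinates of $\varphi_i$ in a homogeneous basis of $E_i$ are cocycles. They have degree at most $2r=\ell-t$, and hence define classes in $\mathcal H$.

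By (8), these cocycles become coboundaries after precomposition with $\tilde f^{\,2}$. Thus
$$\varphi_i\tilde f^{\,2}=\sigma\partial\quad\text{on }E_i^{\le t-2}$$
for some map $\sigma:E_{i-1}^{\le t-2}\to E_i$ of degree $2r+2$. Extend $\sigma$ by zero on the other terms of the complex. Then $\varphi\tilde f^{\,2}-\sigma\partial-\partial\sigma$ proves the claim for $r+1$.

Take $r=m$. Since $E_0=E_0^{\le3m+1}$, we obtain an endomorphism $\varphi_0$ of $E_0$ of degree $2m$ that lifts $\mu^{2m}$. Since $\varphi_1=0$,
$$\varphi_0\text{ kills every element of }\ker(E_0\to M)\text{ of degree at most }3m+1. \tag{9}$$

*Step 4: commuting matrices.* Choose a regular linear form $w$. For each coordinate $z_i$, put $v_i=z_iw^{T-1}$ and
$$\Theta_i=\varphi_0\tilde v_i\in\operatorname{End}_{P'}(E_0).$$
These endomorphisms have degree $2m+1$, and
$$\Theta_i\Theta_j-\Theta_j\Theta_i=\varphi_0\,(\tilde v_i\varphi_0\tilde v_j-\tilde v_j\varphi_0\tilde v_i).$$
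The bracket has degree $2m+2$ and lifts the zero endomorphism of $M$. It therefore sends the generators of $E_0$ to elements of $\ker(E_0\to M)$ of degree at most $3m+1$. By (9), the $\Theta_i$ commute.

Let $\mathcal A\subset\operatorname{End}_{P'}(E_0)$ be the commutative graded $P'$-algebra they generate. It is finite and torsion-free over $P'$. Hence each irreducible component $W_\alpha$ of $\operatorname{Proj}\mathcal A$ maps finitely onto $\mathbb P^{m-1}$, say with degree $n_\alpha$. Over the fraction field of $P'$, the algebra $\mathcal A$ acts faithfully on a space of dimension $\operatorname{rank}E_0$. So $\sum_\alpha n_\alpha\le DT^{m-1}$.

On $W_\alpha$, the $\Theta_i$ are sections of the pullback of $\mathcal O(2m+1)$. Together with $P'_{2m+1}$ they define a finite morphism whose image has degree at most $(2m+1)^{m-1}n_\alpha$. Let $Z$ be the union of the closures of the images of the $W_\alpha$ under $(\Theta_1:\dots:\Theta_k)$, where this map is defined. Linear projection does not increase degree, so
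$$\dim Z\le m-1,\qquad\deg Z\le(2m+1)^{m-1}DT^{m-1}.$$

Finally, let $p\in V$ be a point at which $f$, $g$, $w$ and some element of $B$ are nonzero. Evaluation at a vector representing $p$ gives a nonzero linear functional $E_0\to M\to\mathbb F$. This functional is a common eigenvector for $P'$ and the $\Theta_i$. It therefore defines an algebra homomorphism $\mathcal A\to\mathbb F$ with
$$\Theta_i\longmapsto\big((g^Tf)^{2m}g^Tw^{T-1}\big)(p)\cdot z_i(p).$$
The common factor is nonzero, so $p\in Z$. Such points are dense in every component of $V$ not contained in $V'$. ∎

**Lemma 8.** *Let $V$ have an $(m,c)$-model with $m\ge2$. Suppose that $h_V(T)\le\theta kT^{m-1}$ for some $T\ge2c$. Then $V\subset L\cup V''$, where $L$ is linear of rank $O_{m,c}(\theta k)$, and $V''$ is empty or has an $(m-1,c')$-model with $c'=O_{m,c,T}(1)$.*

*Proof.* Put $t=\lfloor T/c\rfloor-1\ge1$. Since $N_t\subset R_{at+b}$ and $at+b\le T$, we have
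$$\rho:=\frac{\dim N_t}{\dim P_t}\le(m-1)!\,(2c)^{m-1}\theta k.$$

Write a basis of $\mathrm{Rel}_t$ as the rows of a matrix with $D$ columns. Let $r$ be its rank over the fraction field of $P$. Projection onto some $r$ columns is injective on the row space, so $\dim\mathrm{Rel}_t\le r\dim P_t$. Thus $D-r\le\rho$.

Change the variables $x_i$ linearly so that the matrix has rank $r$ at $(0,\dots,0,1)$, and let $Y'$ be the span of $x_1,\dots,x_{m-1}$. Then
$$N_t=Y'N_{t-1}+U$$
for some subspace $U$ of dimension $D-r\le\rho$. By induction, $N_{t+j}=Y'^{\,j}N_t+Y^jU$ for all $j\ge1$. In particular, $N_{t+3}/Y'^{\,3}N_t$ has dimension at most $m^3\rho$.

Apply Lemma 1 to the bilinear map
$$N_{t+2}\times R_1\to N_{t+3}/Y'^{\,3}N_t,\qquad(u,s)\mapsto gsu.$$
We obtain $u_0\in N_{t+2}$ and $S_0\subset R_1$ of codimension at most $m^3\rho$ such that, for $f\in S_0$,
$$gfu_0\in Y'^{\,3}N_t,\qquad gfN_{t+2}\subset Y'^{\,3}N_t+gR_1u_0.$$
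Multiplying the second inclusion by $gf$ and using the first gives $(gf)^2N_{t+2}\subset Y'^{\,3}N_{t+1}$. Hence
$$g^3f^2R_1N_{t+1}\subset Y'^{\,3}N_{t+1}. \tag{10}$$

Let $L$ be the zero locus of $S_0$ in the span of $V$. Its rank is at most $m^3\rho$. Let $V''$ be the union of the components not contained in $L$, and choose $f\in S_0$ regular on $V''$.

Every monomial of degree $2m+3$ in $m-1$ variables is divisible by the cube of a variable. So, with $B''=Y'^{\,2m}N_{t+1}$, inclusion (10) gives
$$(g^3f^2)R_1B''\subset\langle x_1^3,\dots,x_{m-1}^3\rangle B''.$$
The space $N_{t+1}\supset(gR_1)^{t+1}B$ contains a regular form. By (10), $Y'$ vanishes identically on no component of $V''$. Hence $B''$ contains a form regular on $V''$. The degrees of all these forms, and the ratio $\dim B''/k$, are bounded in terms of $m,c,T$. This is the required model. ∎

*Proof of Proposition 6.* If $m=1$, then $g^tR_tB\subset x_1^tB$. So $h_V(t)\le ck$ for all $t$, and $V$ consists of at most $ck$ points.

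If $m\ge2$, choose $\theta$, depending only on $m,c,\varepsilon$, so that the rank in Lemma 8 is at most $\varepsilon k/2$. Apply Lemma 7 to $V$, then Lemma 8 to $V'$, and then the induction hypothesis with $\varepsilon/2$ to $V''$. Take the span of the two linear subspaces and the union of the two sets $Z$. ∎

*Proof of Theorem A(2).* Apply Lemma 3 with $\delta=\varepsilon/6$. Let $V$ be the union of the components of $X$ not contained in the zero locus of $S_2$, and choose $f\in S_2$ regular on $V$. The inclusion $fS\cdot S\subset Y_1Y_2S$ gives a $(\lceil6K/\varepsilon\rceil^2,2)$-model of $V$.

Apply Proposition 6 and Theorem A(1), both with $\varepsilon/3$. Let $L$ be the span of the two resulting subspaces and the zero locus of $S_2$. Every component of $X$ not contained in $L$ lies in $Z$, and so is a component of $Z\cap X$.

Finally, $\deg(Z\cap X)\le2^{\dim Z}\deg Z$. To see this, cut each component of $Z$ not contained in $X$ by a defining quadric that does not vanish on it, and repeat. Each cut lowers the dimension and at most doubles the degree. ∎

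## 6. Proofs of Theorems C and D

*Proof of Theorem C.* For (1), apply Theorem A(2) to the quadrics through the columns. By the hypothesis on the dual distance, the columns are distinct points and at most $\varepsilon k$ of them lie in $L$. At most $C(K,\varepsilon)k$ of the others are isolated points of $X$. Take $W$ to be the union of the positive-dimensional components not contained in $L$.

For (2), a basis of $S$ is the generic point of an irreducible variety spanning $\mathbb P^{k-1}$. Apply Theorem A(2) with $\varepsilon=1/2$ to the quadrics containing this variety. Let $W$ be a component of $X$ that contains it. Since $W$ spans $\mathbb P^{k-1}$, it is not contained in $L$. ∎

We use the theorem of Couvreur and Zémor [CZ, Theorem 1] in the following form. If an irreducible variety $W$ spans $\mathbb P^{k-1}$ and $h_W(2)\le2k-1+\gamma\le3k-4$, with $\gamma\ge0$, then $W$ is a curve of geometric genus $g\le\gamma$. Moreover, its linear forms lie in a Riemann–Roch space of dimension at most $k+\gamma-g$. Riemann's inequality then gives $\deg W\le k-1+\gamma$.

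*Proof of Theorem D.* Apply Theorem A(2) to the quadrics through $\Gamma$, with $K=3$ and $\varepsilon=1/2$. A proper linear subspace of rank $r$ contains at most $r$ points of $\Gamma$. The span of an irreducible variety $W$ has rank at most $\deg W+\dim W$. So $L$ and the components of $X$ that do not span $\mathbb P^{k-1}$ together contain at most $C_0k$ points of $\Gamma$, for an absolute constant $C_0$.

Some component therefore spans $\mathbb P^{k-1}$. By [CZ], each such component is a curve of the required degree and genus. We show that there is only one.

Suppose that $W_1$ and $W_2$ are two such curves. Let $\Delta=\Delta_1\sqcup\Delta_2$ be their section by the generic hyperplane. Each $\Delta_i$ spans that hyperplane, and
$$h_\Delta(2)\le h_{W_1\cup W_2}(2)-k\le2k-4. \tag{11}$$
The code $\mathcal D$ with columns $\Delta$ has dimension $k-1$. Kneser's theorem for codes [MZ, Theorem 3.3 and Lemma 2.10] says that $\dim\mathcal D^2\ge2(k-1)-s$, where $s$ is the number of coordinate blocks in the decomposition of $\mathcal D^2$ into indecomposable codes. So $s\ge2$.

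The Galois group of the generic hyperplane permutes these blocks. It is doubly transitive on each $\Delta_i$, because the variety of triples $(p,q,\Pi)$, with $p\ne q$ on $W_i$ and $\Pi$ a hyperplane through both, is irreducible. There are two cases.

- If no block meets both $\Delta_1$ and $\Delta_2$, then $h_\Delta(2)=h_{\Delta_1}(2)+h_{\Delta_2}(2)\ge2(k-1)$.
- Otherwise, by transitivity, every block meets both. By double transitivity and $s\ge2$, each block contains exactly one point of $\Delta_1$. There are then at least $k-1$ blocks. Each contains two distinct points and so contributes at least $2$ to $h_\Delta(2)$.

Both cases contradict (11). So there is a unique spanning component $W$, and it contains all but at most $C_0k$ points of $\Gamma$.

Finally, suppose that $\Gamma$ is the generic hyperplane section of an irreducible curve in characteristic zero. The Galois group is transitive on $\Gamma$, and it preserves $W$ by uniqueness. Since $W$ meets $\Gamma$, it contains $\Gamma$. The statement for a general hyperplane follows by specialization. ∎
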